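\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\arabic*.,wide=0pt}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}

\title{Extensive chaos in a scalar delay differential equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1982 Farmer observed numerically that the dimension of the chaotic attractor of a scalar delay differential equation (DDE) grows linearly with the delay, while its entropy stays roughly constant. We prove that this law holds for a deterministic, autonomous equation of the form that he considered. We construct a single smooth function $f$ such that, for \emph{every} sufficiently large $\tau$, the equation $\dot x(t)=-x(t)+f(x(t-\tau))$ has a uniformly hyperbolic attractor with a physical SRB measure. The number of positive Lyapunov exponents is proportional to $\tau$ up to a bounded error, each of them is of order $1/\tau$, the dimension is of order $\tau$ and the entropy is of order one. The attractor consists of trains of chaotic pulses, and the main step is to keep these pulses apart along all orbits, uniformly in their number. Feedback functions with these properties are uniformly dense among the bounded continuous functions.
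\end{abstract}

\noindent\textbf{Keywords:} delay equation, large delay, Farmer's law, hyperbolic attractor, SRB measure, Lyapunov exponent, extensive chaos.

\noindent\textbf{MSC:} Primary 34K23; Secondary 37D45, 37L30.

\section{Introduction}
Let $B$ generate a $\mathcal{C}_0$-semigroup on a Banach space $Y$. The abstract DDE
\begin{equation}\label{eq:abstract}
\dot x(t)=Bx(t)+F(x_t),\qquad x_t(\theta):=x(t+\theta),
\end{equation}
has an infinite-dimensional state space, and much of its theory serves to show that only finitely many dimensions matter. Near an equilibrium this is the content of the center manifold theorem, see \cite{DGVW} for the sun-reflexive case and \cite{Janssens} for the general case. Globally, and under compactness assumptions, attractors have finite dimension \cite{MalletParet,Thieullen}. These are upper bounds. Here we ask for the opposite bound: how many degrees of freedom does a \emph{typical} solution really use?

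This question is already difficult for $Y=\RR$ and
\begin{equation}\label{eq:dde}
\dot x(t)=-x(t)+f(x(t-\tau)).
\end{equation}
For the Mackey--Glass nonlinearity, Farmer \cite{Farmer} found numerically that the dimension of the observed attractor increases about linearly with $\tau$, whereas the metric entropy remains about constant. Later computations found the same scaling in other delay equations, with a number of positive Lyapunov exponents proportional to $\tau$ \cite{Lepri}. We call it \emph{Farmer's law}. It underlies the view of a long delay as a spatial dimension \cite{GP}.

Rigorous results on chaos in scalar DDEs have a different character. For step-like and other specially constructed nonlinearities, see \cite{HW,HaleLin,LWW,LW}. For the Mackey--Glass equation itself, H\'enot, Lessard and Mireles James \cite{HLM} recently gave a computer-assisted proof of a transverse homoclinic orbit. These results concern a fixed delay and low-dimensional chaos, and in the smooth case the chaotic sets need not attract. Hyperbolic attractors of delay systems have been studied numerically \cite{KP,KK}. We know of no earlier proof of Farmer's law for a physical measure of any deterministic equation \eqref{eq:dde}.

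Let $\Sigma$ be the semiflow of \eqref{eq:dde} on $X:=C([-\tau,0],\RR)$. A compact invariant set $\cA\subseteq X$ is a \textbf{hyperbolic attractor} if it attracts a neighborhood uniformly, $\Sigma$ restricts to a topologically transitive flow on $\cA$, and there is a continuous invariant splitting $X=E^u\oplus E^0\oplus E^s$ over $\cA$. Here $E^0$ is the flow direction, $E^u$ is finite-dimensional and uniformly expanded, and $E^s$ is uniformly contracted. An invariant probability measure $\mu$ on $\cA$ is an \textbf{SRB measure} if it has absolutely continuous conditional measures on unstable manifolds. It is \textbf{physical} if
\[
\frac1T\int_0^T\delta_{\Sigma(t,\varphi)}\,dt\to\mu\qquad\text{weakly as }T\to\infty
\]
for all $\varphi$ in a neighborhood of $\cA$, outside a shy set. A Borel set is \textbf{shy} if all its translates are null for some compactly supported probability measure. Finite unions of shy sets are shy \cite{HSY}.

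\begin{theorem}\label{thm:main}
Let $0<\gamma<1$. There exist a compactly supported $f\in C^\infty(\RR)$ and positive constants $P,\lambda_*,K,\tau_0$ such that, for every $\tau\ge\tau_0$, equation \eqref{eq:dde} has a hyperbolic attractor $\cA_\tau$ with an ergodic, physical SRB measure $\mu_\tau$. The number $N:=\dim E^u$ satisfies $|N-\tau/P|\le K$, and the following statements hold.
\begin{enumerate}[label=\roman*.]
\item Exactly $N$ Lyapunov exponents of $\mu_\tau$ are positive, and they lie between $(1-\gamma)\lambda_*/\tau$ and $(1+\gamma)\lambda_*/\tau$. One exponent is zero and all others are negative.
\item The entropy of $\mu_\tau$ is the sum of its positive exponents and lies between $(1-\gamma)\lambda_*/P$ and $(1+\gamma)\lambda_*/P$. The topological entropy of $\cA_\tau$ tends to $\lambda_*/P$ as $\tau\to\infty$.
\item The Hausdorff and Kaplan--Yorke dimensions of $\mu_\tau$ and the upper box dimension of $\cA_\tau$ lie between $N+1$ and $KN$.
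\item The flow on $\cA_\tau$ is a suspension of the product of $N$ dyadic solenoids.
\end{enumerate}
\end{theorem}

The essential point is that $f$ does not depend on $\tau$. It is constructed for the purpose, and we make no claim about the Mackey--Glass nonlinearity itself.

\subsection{Structure and outline}
The solutions in $\cA_\tau$ are trains of pulses, about $N$ in each delay interval. Every pulse produces a daughter pulse one delay later and passes on to it a chaotic internal state. This resembles a lattice of weakly coupled hyperbolic maps \cite{BS}, but in an autonomous equation nothing holds the lattice sites in place. The pulses must space themselves by means of their exponential tails, and the same tails transmit the chaos. The spacing relaxes only diffusively, so even weak chaotic forcing may accumulate and cause collisions when $N$ is large. Turaev and Zelik \cite{TZ} met this drift for Ginzburg--Landau solitons and selected orbits along which it is arrested. For an attractor it must be arrested along \emph{all} orbits. We achieve this by making the chaotic part of each tail a high-order difference in time. The response of the train to such a forcing is bounded uniformly in $N$, see Lemma~\ref{lem:kernel}.

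In Section~\ref{sec:neuron} we realize angle doubling in a scalar recurrence whose memory kernel is such a difference. The device of emulating a network by one time-multiplexed neuron is borrowed from \cite{SY}. In Section~\ref{sec:lattice} we show that the recurrence for a whole train has a hyperbolic attractor. In Section~\ref{sec:feedback} we construct $f$ so that \eqref{eq:dde} reduces exactly to that recurrence. The idea that locally constant feedback gives exact finite-dimensional reductions goes back to \cite{HW,HaleLin,LWW}. Section~\ref{sec:proof} completes the proof and gives two consequences.

\subsection{Conventions and notation}\label{sec:conventions}
\begin{enumerate}[label=\roman*.,wide=0pt]
\item A power series $a(z)=\sum_{i\ge0}a_iz^i$ acts on sequences by $(a(z)w)_j:=\sum_i a_iw_{j-i}$. We put $\|a\|_\rho:=\sum_i|a_i|\rho^i$ and $\|a\|:=\|a\|_1$. Given $N\ge2$, we always write $q:=z^N$.
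\item The letter $K$ denotes constants that may change from line to line. They never depend on $N$ or $\tau$, and neither do the constants in $O(\cdot)$.
\item The dyadic solenoid is the set of sequences $(Z_t)_{t\in\ZZ}$ in the unit circle with $Z_{t+1}=Z_t^2$, equipped with the shift.
\end{enumerate}

We use two classical results.
\begin{description}
\item[(D)] Let $T_j$, $j\in\ZZ$, be matrices with $\|T_j^{\pm1}\|\le K$. Suppose that for every bounded sequence $b$ the equation $x_j=T_jx_{j-1}+b_j$ has exactly one bounded solution, and that $\|x\|_\infty\le K\|b\|_\infty$. Then the homogeneous equation has an exponential dichotomy, with constants depending only on $K$. Its unstable space corresponds to the solutions that are bounded for $j\le0$. See \cite[Section 7.6]{Henry} and \cite[Chapter 2]{Palmer}.
\item[(S)] A transitive hyperbolic attractor of a $C^2$ diffeomorphism in finite dimension carries a unique SRB measure. This measure is ergodic, its entropy is the sum of its positive exponents, and Lebesgue almost every nearby point is generic for it. See \cite[Chapter 4]{Bowen} and \cite{Young}.
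\end{description}

\section{A single neuron with memory}\label{sec:neuron}
\subsection{The model recurrence}
On $\mathbb{C}=\RR^2$ consider $G(Z):=Z^2(2-|Z|^2)$. For $|Z|^2\le2$ we have $|G(Z)|=1-(|Z|^2-1)^2$. If $|Z|=1$, then $G(Z)=Z^2$, and $DG(Z)$ sends $Z$ to $0$ and $iZ$ to $2iZ^2$.

For $\alpha=(a,b)\in\{1,2\}\times\{1,\dots,5\}$ put $\mathbf{a}_\alpha:=(1,b)$ if $a=1$ and $\mathbf{a}_\alpha:=(b,1)$ if $a=2$. Define $S:\RR^{10}\to\RR^2$ by $(Su)_a:=\sum_bu_{(a,b)}$. The $n$-th powers of five pairwise independent linear forms span the homogeneous polynomials of degree $n\le4$ in two variables. Hence there are polynomials $g_\alpha$ with
\[
G(Z)=S\bigl(g_\alpha(\mathbf{a}_\alpha\cdot Z)\bigr)_\alpha .
\]
This identity is preserved if we add $L(-1)^b\binom{4}{b-1}s$ to each $g_{(a,b)}(s)$. Taking $L$ large, we may assume that $g_\alpha'\ne0$ on $[-10,10]$.

Assign to the ten indices $\alpha$ the ten numbers $n_\alpha=20\cdot2^i$, $1\le i\le10$, and put $p:=20\cdot2^{12}$. An integer is \textbf{active} if it is congruent to some $n_\alpha$ modulo $p$. For $\alpha$ and $\alpha'=(a',b')$ set
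\[
\omega_l:=10^{-3}(\mathbf{a}_\alpha)_{a'}\qquad\text{for }l=p+n_\alpha-n_{\alpha'},
\]
and set $\omega_l:=0$ for all other $l$. This is consistent, because $l\ne p$ determines $(\alpha,\alpha')$, while $l=p$ always gives $10^{-3}$. Also $\sum\omega_l\le\frac12$. Define
\[
\bar H(q):=(1-q)^{10}\Bigl(1-\sum_l\omega_lq^{l-1}\Bigr),\qquad k(q):=q(1-q)\bar H(q).
\]
If $20$ divides $l$, then the coefficient of $q^l$ in $k$ is $-\omega_l$. The only zero of $k$ on the unit circle is $1$.

Let $g_{\max}:=\max_\alpha\max_{[-10,10]}|g_\alpha|$ and $\varrho:=\|k\|(g_{\max}+1)+1$. Choose a $p$-periodic sequence $y^*$ with mean zero whose $p$ values are more than $2\varrho$ apart. There is a $p$-periodic sequence $w^*$ with $\sum_lk_lw^*_{n-l}=y^*_n$ for all $n$. Put $J_n:=y_n^*+[-10^{-2},10^{-2}]$ for active $n$ and $J_n:=y_n^*+[-\varrho,\varrho]$ otherwise. On $J:=\bigcup J_n$ define
\[
\bar\Psi(y_n^*+s):=\begin{cases}w_n^*+g_\alpha(-10^3s)&\text{if }n\equiv n_\alpha,\\ w_n^*&\text{if $n$ is not active.}\end{cases}
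\]
The model recurrence is
\begin{equation}\label{eq:model}
w=\bar\cF(w),\qquad\bar\cF(w)_j:=\bar\Psi\bigl((k(q)w)_j\bigr).
\end{equation}
Write $j=n(j)N+\nu$ with $0\le\nu<N$, and call $j$ active if $n(j)$ is active. Then \eqref{eq:model} consists of $N$ independent equations, one for each $\nu$. We put
\[
Z_{t,\nu}:=S\bigl(w_{(tp+n_\alpha)N+\nu}-w^*_{n_\alpha}\bigr)_\alpha .
\]

\begin{definition}
A sequence $(w_j)_{j\le j_0}$, with $j_0\le\infty$, is an \textbf{$\eta$-chain} if $(k(q)w)_j\in J_{n(j)}$ and $|w_j-\bar\cF(w)_j|\le\eta$ for all its indices, and $\bigl||Z_{t,\nu}|-1\bigr|\le\frac1{10}$ whenever $Z_{t,\nu}$ is defined. A $0$-chain on $\ZZ$ is called \textbf{exact}.
\end{definition}

\begin{lemma}\label{lem:chains}
There is a constant $K_0$ such that, for all small $\eta$ and all $N$, the following statements hold.
\begin{enumerate}[label=\roman*.]
\item For an $\eta$-chain and $j\le j_0+1$, the point $(k(q)w)_j$ lies in $J_{n(j)}$ at distance at least $10^{-3}$ from its endpoints. Any $w_{j_0+1}$ within $\eta$ of $\bar\cF(w)_{j_0+1}$ extends the chain.
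\item The map $w\mapsto(Z_{t,\nu})$ identifies the exact chains with the product of $N$ dyadic solenoids. Every $\eta$-chain on $\ZZ$ is uniformly within $K_0\eta$ of an exact chain.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|w_j-w^*_{n(j)}|\le g_{\max}+\eta$ for active $j$ and $|w_j-w^*_{n(j)}|\le\eta$ otherwise. So $(k(q)w)_j$ is within $\varrho-1$ of $y^*_{n(j)}$. For $j=(tp+n_\alpha)N+\nu$, the choice of $\omega_l$ gives more precisely
\[
(k(q)w)_j=y^*_{n_\alpha}-10^{-3}\,\mathbf{a}_\alpha\cdot Z_{t-1,\nu}+O(\eta),
\]
and $|\mathbf{a}_\alpha\cdot Z_{t-1,\nu}|<6$. Consequently
\[
Z_{t,\nu}=G(Z_{t-1,\nu})+O(\eta),\qquad \bigl||Z_{t,\nu}|-1\bigr|\le\tfrac12\bigl||Z_{t-1,\nu}|-1\bigr|+O(\eta).
\]
This proves the first statement. It also shows that $|Z_{t,\nu}|=1+O(\eta)$, and that the arguments satisfy $\vartheta_{t+1}=2\vartheta_t+e_t$ modulo $2\pi$, with $e_t=O(\eta)$. The angles $\vartheta_t+\sum_{i\ge0}2^{-i-1}e_{t+i}$ form a true orbit of the doubling map. The second statement follows.
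\end{proof}

\subsection{The linearized model}
For $\Gamma\ge1$ let $\ell_\Gamma$ be the space of sequences on $\ZZ$ with finite norm $\sup_j\Gamma^{-j/(pN)}|w_j|$. Let $\ell_\Gamma^-$ be its analogue on $j\le0$.

\begin{lemma}\label{lem:linear}
Let $\Gamma\ne2$ and let $\bar w$ be exact. Then $I-D\bar\cF(\bar w)$ is invertible on $\ell_\Gamma$, and the norm of its inverse has a bound depending only on $\Gamma$. Its kernel in $\ell_\Gamma^-$ has dimension $N$ if $\Gamma<2$ and dimension $0$ if $\Gamma>2$.
\end{lemma}
\begin{proof}
Fix $\nu$ and consider $(I-D\bar\cF(\bar w))w'=w''$. At indices that are not active this reads $w'_j=w''_j$. Collect the active entries in vectors $w'_t\in\RR^{10}$ and put $Z_t':=Sw'_t$. The remaining equations are
\[
w'_{t,\alpha}=g_\alpha'(\mathbf{a}_\alpha\cdot Z_{t-1,\nu})\,\mathbf{a}_\alpha\cdot Z'_{t-1}+b_{t,\alpha},
\]
where $b$ is a bounded linear function of $w''$. So it suffices to solve $Z_t'=DG(Z_{t-1,\nu})Z'_{t-1}+Sb_t$. In the orthonormal frames $(Z_{t,\nu},iZ_{t,\nu})$ this equation has the constant matrix $\operatorname{diag}(0,2)$, and both claims follow.
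\end{proof}

We now fix some constants. Put $\Gamma_\pm:=2^{1\pm\gamma/2}$ and let $K_1$ bound the inverses in Lemma~\ref{lem:linear} for $\Gamma\in\{1,\Gamma_-,\Gamma_+\}$. Choose $0<r<10^{-2}$, independently of $N$, such that $\|k\|r\le10^{-4}$ and
\begin{equation}\label{eq:radius}
\|D\bar\cF(w)-D\bar\cF(\bar w)\|\le\frac1{4K_1}\qquad\text{if $\bar w$ is exact and }\|w-\bar w\|_\infty\le r .
\end{equation}
Here the operator norm is taken on $\ell^\infty$. Finally, fix $\eta>0$ so small that Lemma~\ref{lem:chains} applies, $\eta\le1/(4K_1)$ and $(K_0+2K_1)\eta\le r$.

\section{The recurrence for a train of pulses}\label{sec:lattice}
Let $d:=\deg\bar H$. For small $\eta_1>0$ put
\[
H(q):=(1-q)^{10}\Bigl(1-\sum_l\omega_lq^{l-1}+\eta_1\sum_{i=1}^{d-10}(-q)^i\Bigr),\qquad\Psi(y):=\bar\Psi(y)+\eta_1y .
\]
Both factors of $H$ have nonzero coefficients of alternating sign. Hence the same is true of the coefficients $H_0=1,H_1,\dots,H_d$ of $H$. Moreover $|\Psi'|\ge\eta_1$ on $J$.

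Let $\eps,\delta\in(0,\frac12)$, let $\Lambda$ be large, and let $\tilde\Psi$ be smooth near $J$. Put $P:=\log(1/\eps)$ and $N:=\lfloor P^{-1}\log\Lambda\rfloor$. We study the recurrence
\begin{equation}\label{eq:rec}
\begin{aligned}
C_j&=V_{j-1}+(1-\eps)\Lambda C_{j-N},&\qquad V_j&=C_j+\sum_{i=0}^dH_i\Lambda^i\Phi_{j-iN},\\
\Phi_j&=\delta\Lambda^2V_{j-2N}\tilde\Psi(y_{j-N}),& y_j&:=\frac1\delta\Bigl(\frac{V_j}{\Lambda V_{j-N}}-1\Bigr).
\end{aligned}
\end{equation}
In Section~\ref{sec:feedback} the $j$-th pulse will occur around time $\log V_j$ and leave the tail $V_je^{-t}$.

A statement holds \textbf{for suitable parameters} if it holds when $\eta_1$ is small, $\eps$, $\delta$ and $\|\tilde\Psi-\Psi\|_{C^1(J)}$ are small in terms of $\eta_1$, and $\Lambda$ is large in terms of all these. In this section the constants $K$ do not depend on the parameters, while $K_\eps$ may depend on $\eps$.

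\subsection{A uniform bound for the response of the train}
Let $\eps_N\in(0,1)$ be the unique solution of $(1-\eps)\Lambda\eps_N^N=1-\eps_N$, and put $\theta:=\Lambda\eps_N^N$. Since $1\le\Lambda\eps^N<e^P$, comparison of the two sides gives
\[
\eps e^{-P/N}<\eps_N\le\eps,\qquad 0\le\theta-1=\frac{\eps-\eps_N}{1-\eps}\le\frac1N .
\]
Substitute $V_j=\eps_N^{-j}v_j$ and $\Phi_j=\eps_N^{-j}u_j$, and eliminate $C$. Then \eqref{eq:rec} becomes
\begin{equation}\label{eq:normalized}
\Delta(z)v=\bigl(1-(1-\eps_N)q\bigr)H(\theta q)u,\qquad u_j=\delta\theta^2v_{j-2N}\tilde\Psi(y_{j-N}),
\end{equation}
where $\Delta(z):=1-\eps_Nz-(1-\eps_N)z^N$. We factor $\Delta=(1-z)Q$, with $Q(z)=\eps_N+(1-\eps_N)(1+z+\dots+z^{N-1})$, and remove the pole at $z=1$:
\[
\beta:=\frac{\eps_NH(\theta)}{Q(1)},\qquad\cL(z):=\frac{(1-(1-\eps_N)q)H(\theta q)}{\Delta(z)}-\frac\beta{1-z}.
\]
The zero of order ten of $H$ gives $|\beta|\le KN^{-10}$.

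\begin{lemma}\label{lem:kernel}
Let $\rho:=1+N^{-4}$. If $N$ is large in terms of $\eps$, then $Q$ has no zeros in $|z|\le\rho$ and
\[
\|\cL-H(q)\|_\rho\le K\eps .
\]
\end{lemma}
\begin{proof}
\begin{steps}
\item We begin with crude bounds. Clearly $\Delta\ne0$ in the open unit disk. On the unit circle $\operatorname{Re}\Delta\ge\frac12\eps_N|1-z|^2$, so $|Q|\ge\eps_N/(2N)$ if $|1-z|\ge1/N$. If $|1-z|\le1/N$, then $\operatorname{Re}z^i\ge\frac12$ for $i<N$, and the same bound holds. Since $|Q'|\le2N^2$ for $|z|\le1+1/N$, we get
\[
|Q(z)|\ge\frac{\eps_N}{4N}\qquad\text{for }1\le|z|\le\rho_1:=1+\frac{\eps_N}{8N^3}.
\]
For a polynomial $W$ of degree at most $dN+1$, the function
\[
[W]:=\frac W\Delta-\frac{W(1)}{Q(1)(1-z)}
\]
is analytic on $|z|\le\rho_1$. Cauchy's estimate gives
\begin{equation}\label{eq:cauchy}
|[W]_i|\le K_\eps N^4\rho_1^{-i}\|W\|,\qquad\|[W]\|\le K_\eps N^7\|W\| .
\end{equation}

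\item Next we prove that
\begin{equation}\label{eq:third}
\bigl\|\eps_Nz(1-q)^3/\Delta\bigr\|\le K\eps .
\end{equation}
With $\Pi(q):=\eps_N/(1-(1-\eps_N)q)$ we have $\eps_Nz/\Delta=\sum_{n\ge1}z^n\Pi(q)^n$. The coefficients of $\Pi^n$ form a negative binomial distribution, which is unimodal. So $\|(1-q)\Pi^n\|$ is twice the largest of them. For $n=1$ this is $2\eps_N$. For $n\ge2$ and $|s|\le\pi$,
\[
|\Pi(e^{is})|^n\le\Bigl(1+\frac{s^2}{5\eps^2}\Bigr)^{-n/2}\le\Bigl(1+\frac{ns^2}{10\eps^2}\Bigr)^{-1},
\]
and Fourier inversion gives $\|(1-q)\Pi^n\|\le K\eps n^{-1/2}$. Since $\|\Pi\|=1$, it follows that $\|(1-q)^3\Pi^n\|\le K\eps$ for $n\le2$, and
\[
\|(1-q)^3\Pi^n\|\le\|(1-q)\Pi^{\lfloor n/3\rfloor}\|^3\le K\eps^3n^{-3/2}\qquad\text{for }n\ge3 .
\]
Summation over $n$ proves \eqref{eq:third}.

\item We have $\cL=H(\theta q)+\mathcal{K}$ with $\mathcal{K}:=[\eps_NzH(\theta q)]$. Expanding $(1-\theta q)^{10}=((1-q)+(1-\theta)q)^{10}$ shows that
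\[
H(\theta q)=(1-q)^3W_1(q)+W_2(q),\qquad\|W_1\|\le K,\quad\|W_2\|\le KN^{-8}.
\]
So \eqref{eq:third} and \eqref{eq:cauchy} give $\|\mathcal{K}\|\le K\eps+K_\eps/N$. For $i\le N^4/2$ we have $\rho^i\le2$. By \eqref{eq:cauchy}, the terms with $i>N^4/2$ contribute at most $K_\eps N^7e^{-N/K_\eps}$ to $\|\mathcal{K}\|_\rho$. Finally, $\|H(\theta q)-H(q)\|_\rho\le K/N$. \qedhere
\end{steps}
\end{proof}

\subsection{The return map}
The state of \eqref{eq:normalized} is
\[
\mathbf{s}_j:=(v_j,\dots,v_{j-2N+1};\,u_j,\dots,u_{j-(d+1)N+1})\in\RR^{(d+3)N}.
\]
The first equation in \eqref{eq:normalized} has the form $\mathbf{s}_j=A\mathbf{s}_{j-1}+\mathbf{b}u_j$. The nonzero eigenvalues of $A$ are the reciprocals of the zeros of $\Delta$. So $1$ is a simple eigenvalue, with eigenvector $\mathbf{1}:=(1,\dots,1;0,\dots,0)$. By Lemma~\ref{lem:kernel}, the invariant complement $\EE$ carries a norm in which $\|A|_\EE\|\le1/\rho$. The response of $v$ to a unit impulse tends to $\beta$, so $\mathbf{b}=\beta\mathbf{1}+\mathbf{b}_0$ with $\mathbf{b}_0\in\EE$.

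The recurrence is homogeneous of degree one. We factor out the scaling by writing
\[
\mathbf{s}_j=a_j(\mathbf{1}+\delta\be_j),\quad\be_j\in\EE,\qquad u_j=\delta a_{j-1}w_j .
\]
With $\chi(w):=(1+\delta\beta w)^{-1}$ we obtain $a_j=a_{j-1}/\chi(w_j)$ and
\begin{equation}\label{eq:R}
\be_j=\chi(w_j)(A\be_{j-1}+\mathbf{b}_0w_j),\qquad w_j=\mathcal{W}(s_1,s_2).
\end{equation}
Here $s_1$ and $s_2$ are the entries of $\be_{j-1}$ that correspond to $v_{j-N}$ and $v_{j-2N}$, and
\[
\mathcal{W}(s_1,s_2):=\theta^2(1+\delta s_2)\,\tilde\Psi\Bigl(\frac1\delta\Bigl(\frac{1+\delta s_1}{\theta(1+\delta s_2)}-1\Bigr)\Bigr).
\]
We write \eqref{eq:R} as $\be_j=\cR(\be_{j-1})$.

Consider sequences bounded by $\max|\bar\Psi|+1$. For these, $\|\chi(w_j)A|_\EE\|\le\lambda$ for some $\lambda=\lambda(N)<1$. So the first equation in \eqref{eq:R} has the unique bounded solution
\[
\cE_j(w):=\sum_{i\ge0}A^i\mathbf{b}_0\,w_{j-i}\prod_{l=0}^i\chi(w_{j-l}).
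\]
Let $\cF(w)_j$ be the value of $\mathcal{W}$ at the two entries of $\cE_{j-1}(w)$. It depends only on $(w_i)_{i<j}$.

\begin{lemma}\label{lem:close}
The following holds for suitable parameters. Let $w$ be an $\eta$-chain up to $j-1$, or let $w$ be within $r$ of an exact chain. Then the argument of $\tilde\Psi$ in $\cF(w)_j$ lies in the interior of $J_{n(j)}$, all entries of $\cE_{j-1}(w)$ are bounded by $K$, and
\[
|\cF(w)_j-\bar\cF(w)_j|+\sum_{i<j}\bigl|\partial_{w_i}(\cF-\bar\cF)(w)_j\bigr|\le\eta/2 .
\]
\end{lemma}
\begin{proof}
The entry of $\cE_{j-1}(w)$ that corresponds to $v_{j-n}$, $1\le n\le2N$, equals
\[
\sum_{i\ge1}\cL^{(n)}_iw_{j-i}\prod_{l=1}^i\chi(w_{j-l}),\qquad\cL^{(n)}:=z^n\cL-\beta(z+\dots+z^{n-1}).
\]
Since $|\chi-1|+|\chi'|\le KN^{-10}$, the product differs from $1$ by at most $KN^{-6}\rho^i$. The sum of the moduli of its partial derivatives obeys the same bound. By Lemma~\ref{lem:kernel} these entries are therefore bounded, and the entries corresponding to $u$ are clearly bounded too. Moreover,
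\[
s_1=(qH(q)w)_j+O(\eps),\qquad s_2=(q^2H(q)w)_j+O(\eps),
\]
where the errors also have gradients of $\ell^1$-norm $O(\eps)$. In the same sense $s_1-s_2=(k(q)w)_j+O(\eta_1+\eps)$. By Lemma~\ref{lem:chains} and the choice of $r$, this point keeps a fixed distance from the endpoints of $J_{n(j)}$. On bounded sets of such $(s_1,s_2)$, the function $\mathcal{W}$ is as close as we wish to $\bar\Psi(s_1-s_2)$ in $C^1$.
\end{proof}

\subsection{The attractor of the return map}
\begin{proposition}\label{prop:lattice}
For suitable parameters there is an open set $\cO\subseteq\EE$ with the following properties.
\begin{enumerate}[label=\roman*.]
\item $\cR$ is a $C^\infty$ diffeomorphism of $\cO$ onto a relatively compact subset of $\cO$. Along orbits in $\cO$ we have
\begin{equation}\label{eq:bounds}
y_j\in J,\qquad\frac{V_j}{\Lambda V_{j-N}}=1+O(\delta),\qquad\frac{\Phi_j}{V_j}=O(\delta),\qquad\frac{V_{j-1}}{V_j}\le2\eps .
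\end{equation}
\item On $\Omega:=\bigcap_n\cR^n(\cO)$ the map $\cR$ is conjugate to the tower of height $pN$ over the product of $N$ dyadic solenoids.
\item $\Omega$ is hyperbolic with unstable dimension $N$. The positive Lyapunov exponents of every invariant measure lie between $\log\Gamma_-/(pN)$ and $\log\Gamma_+/(pN)$.
\end{enumerate}
\end{proposition}
\begin{proof}
\begin{steps}
\item \emph{Trapping.} Let $\mathcal{B}$ be the set of all points $\cE_j(w)$, where $w$ is an $\eta$-chain up to $j$. The shift by $pN$ preserves chains, so $\mathcal{B}$ is compact. Let $\cO$ be its open $r_N$-neighborhood, with $r_N>0$ small. Consider $\be=\cE_{j-1}(w)+\mathbf{r}$ with $\|\mathbf{r}\|\le r_N$. The value $w_j$ produced by \eqref{eq:R} differs from $\cF(w)_j$ by at most a constant times $\|\mathbf{r}\|$, hence by less than $\eta/2$. By Lemmas~\ref{lem:close} and \ref{lem:chains} it extends the chain, and
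\[
\cR(\be)=\cE_j(w)+\chi(w_j)A\mathbf{r}.
\]
So $\cR(\overline\cO)\subseteq\cO$, and the remainder $\mathbf{r}$ decays like $\lambda^n$ under iteration. A diagonal argument now shows that
\[
\Omega=\{\cE_j(w):j\in\ZZ,\ w\text{ is an $\eta$-chain on $\ZZ$ with }w=\cF(w)\}.
\]
The bounds \eqref{eq:bounds} follow from Lemma~\ref{lem:close} once $N\ge1/\delta$.

\item \emph{Invertibility.} We recover $\mathbf{s}_{j-1}$ from $\mathbf{s}_j$. Only $u_{j-(d+1)N}$ and $v_{j-2N}$ are missing. The former is given by the first equation in \eqref{eq:normalized}, since $H_d\ne0$. The state $\mathbf{s}_j$ determines $y_j$. If $y_j\in J_{n+1}$, then $y_{j-N}\in J_n$ by step 1. On this interval
\[
\frac{\partial u_j}{\partial v_{j-2N}}=\theta^2\bigl(\delta\tilde\Psi(y_{j-N})-(1+\delta y_{j-N})\tilde\Psi'(y_{j-N})\bigr)\ne0,
\]
because $|\Psi'|\ge\eta_1$. So $v_{j-2N}$ is determined as well, and smoothly. By homogeneity, $\cR$ is a diffeomorphism onto its image.

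\item \emph{Conjugacy.} Let $\bar w$ be exact. By \eqref{eq:radius} and Lemma~\ref{lem:close},
\begin{equation}\label{eq:near}
\|D\cF(w)-D\bar\cF(\bar w)\|\le\frac1{2K_1}\qquad\text{if }\|w-\bar w\|_\infty\le r .
\end{equation}
So $w\mapsto w-(I-D\bar\cF(\bar w))^{-1}(w-\cF(w))$ is a $\frac12$-contraction on this ball, and it moves the center by at most $K_1\eta/2$. Hence $\cF$ has a unique fixed point $\mathcal{H}(\bar w)$ in the ball. It is an $\eta$-chain and lies within $K_1\eta$ of $\bar w$. The same argument for $\bar\cF$ shows that the ball contains no other exact chain, so $\mathcal{H}$ is injective. By Lemma~\ref{lem:chains}, every $\eta$-chain that is fixed by $\cF$ is in the range of $\mathcal{H}$. Compactness and uniqueness make $\mathcal{H}$ continuous for the product topology.

Thus $(\bar w,j)\mapsto\cE_j(\mathcal{H}(\bar w))$, $0\le j<pN$, maps the tower continuously onto $\Omega$ and intertwines the dynamics. It is injective. Indeed, by step 2 a point determines its complete orbit, hence its chain, and the intervals $J_n$ visited by the chain determine $j$.

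\item \emph{Hyperbolicity.} Let $w=\mathcal{H}(\bar w)$ and $\Gamma\in\{1,\Gamma_-,\Gamma_+\}$. The operators in \eqref{eq:near} are lower triangular, so their difference has norm at most $1/(2K_1)$ on $\ell_\Gamma$ as well. Hence
\[
I-(1-s)D\bar\cF(\bar w)-sD\cF(w),\qquad0\le s\le1,
\]
is invertible on $\ell_\Gamma$, with inverse bounded by $2K_1$. By triangularity it is surjective on $\ell_\Gamma^-$. The dimension of the kernel is constant along a continuous path of surjective operators. So the kernel of $I-D\cF(w)$ in $\ell_\Gamma^-$ has dimension $N$ for $\Gamma=1,\Gamma_-$ and dimension $0$ for $\Gamma=\Gamma_+$.

The inhomogeneous variational equation of \eqref{eq:R} along the orbit is
\[
\be'_j=\chi(w_j)A\be'_{j-1}+\mathbf{c}_jw'_j+\mathbf{f}_j,\qquad w_j'=\mathbf{l}_j(\be'_{j-1}),
\]
with bounded vectors $\mathbf{c}_j$ and bounded functionals $\mathbf{l}_j$. Since $\|\chi(w_j)A|_\EE\|\le\lambda<1$, the first equation determines $\be'$ in $\ell_\Gamma$ from $w'$ and $\mathbf{f}$. For $\mathbf{f}=0$ its solution is $\be'_j=D\cE_j(w)w'$. So the second equation says that $(I-D\cF(w))w'$ equals a bounded linear function of $\mathbf{f}$. The system is therefore uniquely solvable in $\ell_\Gamma$, with a bound that is uniform over $\Omega$. Its homogeneous solutions in $\ell_\Gamma^-$ correspond bijectively to the kernel computed above.

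By (D), the cocycle $\Gamma^{-1/(pN)}D\cR$ has a uniform exponential dichotomy over $\Omega$. Its unstable dimensions for $\Gamma=1,\Gamma_-,\Gamma_+$ are $N,N,0$. This is the third statement. \qedhere
\end{steps}
\end{proof}

\section{Construction of the feedback function}\label{sec:feedback}
We fix $\eta_1$, and hence $H$ and $\Psi$. We then choose, in this order, two functions $\psi$ and $m$, a large number $M$, small numbers $\eps$ and $\delta$, and a large number $c$. These determine $f$. Finally we put $\Lambda:=e^{\tau+M}$ and take $\tau$ large. In this section $K$ and $O(\cdot)$ may depend on $H,\psi,m$, but on nothing chosen later.

We work with $\hat x(t):=e^tx(t)$, for which \eqref{eq:dde} reads
\begin{equation}\label{eq:hat}
\frac{d}{dt}\hat x(t)=e^tf(x(t-\tau)).
\end{equation}

\subsection{Zones}
The function $f$ vanishes outside finitely many disjoint intervals, called \textbf{zones}. The zone at \textbf{position} $\sigma$ is $\{e^{-\xi}:|\xi-\sigma M|\le1\}$. It is \textbf{linear with profile} $F_\sigma$ if on this zone
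\[
f(e^{-\xi})=e^{M-\xi}F_\sigma'(\xi-\sigma M),
\]
where $F_\sigma$ is smooth, zero on $(-\infty,-1]$ and constant on $[1,\infty)$. Suppose that $\hat x$ has a constant value $R>0$ while $x$ descends through such a zone. By \eqref{eq:hat}, one delay later this passage adds to $\hat x$ the term
\begin{equation}\label{eq:emission}
\Lambda R\,F_\sigma\bigl(t-\log(\Lambda R)-(\sigma-1)M\bigr).
\end{equation}
Its final value is exactly linear in $R$.

Let $F_0\ge0$ be a nonzero bump function supported in $[-1,1]$, and let $F_1$ be a nondecreasing profile with final value $1$. Put $\kappa_i:=-H_i/H_{i-1}>0$. The zones are as follows, from the highest to the lowest.
\[
\begin{array}{lll}
\text{zone}&\text{position}&\text{profile}\\\hline
\text{correction}&-d-\frac32&-c_1F_0\\[2pt]
\text{clock}&-d-1&\text{final value }1-\eps\\[2pt]
\text{registers, }i=d,\dots,1&1-i\mp\frac{i}{4d}&\pm\kappa_iF_1\\[2pt]
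\text{neuron}&1&\text{not linear}\\[2pt]
\text{reference}&2&\delta\,m(\cdot/\delta)
\end{array}
\]
All zones lie in $[x_-,x_+]$, where $x_-:=e^{-2M-1}$ and $x_+:=e^{(d+3/2)M+1}$. It remains to specify the neuron, the reference, the clock and the correction.

\emph{Neuron and reference.} Let $\psi\in C_c^\infty(\RR)$ extend $\Psi$, with $\int\psi=0$. On the neuron zone put $f(e^{-M}(1+u)):=\psi(u/\delta)$. For $m\in C_c^\infty(\RR)$ define
\begin{equation}\label{eq:Psitilde}
\tilde\Psi(y):=\int_\RR e^{\delta s}\,\psi\Bigl(\frac{e^{-\delta s}(1+\delta y+\delta m(s))-1}{\delta}\Bigr)\,ds .
\end{equation}

\begin{lemma}
By first choosing $m$ and then $\delta$ small, we can make $\|\tilde\Psi-\Psi\|_{C^1(J)}$ arbitrarily small.
\end{lemma}
\begin{proof}
As $\delta\to0$, the function \eqref{eq:Psitilde} tends to $\int\psi(y-s+m(s))\,ds$ in $C^1(J)$. Let $m_0$ be the trapezoid that equals $s$ on $[0,1]$, $1$ on $[1,s_0]$, $s_0+1-s$ on $[s_0,s_0+1]$, and $0$ elsewhere. For $s_0$ large and $y\in J$,
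\[
\int\psi(y-s+m_0(s))\,ds=\psi(y)+\int\psi=\Psi(y).
\]
Take for $m$ a smooth uniform approximation of $m_0$.
\end{proof}

\emph{Clock.} Put $x_c:=e^{(d+1)M}$. On the clock zone let $0\le f\le c$, with $f=c$ on the \textbf{plateau} $[x_c,x_c+\ell]$ and $f=0$ at distance more than $c^{-2}$ from it. Choose $\ell$ such that $e^{-M}\int f(u)u^{-2}\,du=1-\eps$, where the integral is over this zone. This is the final value of the profile. Note that $c\ell\to(1-\eps)e^Mx_c^2$ as $c\to\infty$.

\emph{Correction.} We choose $c_1$ such that
\begin{equation}\label{eq:null}
\int_{x_-}^{x_+}\frac{f(u)}{(c-u)^2}\,du=0 .
\end{equation}
To see that this is possible, multiply by $c^2$ and let $c\to\infty$. The clock contributes $(1-\eps)e^{(2d+3)M}$. The lower zones contribute $O(e^{(2d+1)M})$. The correction contributes
\[
-2c_1\int e^{M-2\xi}F_0\bigl(\xi+(d+\tfrac32)M\bigr)\,d\xi .
\]
So for large $M$ and $c$ there is a unique solution $c_1$. It is \emph{positive} and remains bounded as $c\to\infty$. In particular, $\|f\|_{L^1}$ remains bounded as $c\to\infty$.

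\subsection{Pulse trains}
Consider a solution of \eqref{eq:rec} that satisfies \eqref{eq:bounds}. Put $D_j^i:=H_i\Lambda^i\Phi_{j-iN}$. To each linear zone we assign a \textbf{reading} $R_j^\sigma$. It is $C_j$ for the correction and the clock, and $V_j$ for the reference. For the upper and the lower zone of register $i$ it is, respectively,
\[
C_j+\sum_{l\ge i}D_j^l\qquad\text{and}\qquad C_j+\sum_{l\ge i-1}D_j^l .
\]
All readings are of the form $V_j(1+O(\delta))$.

Let $t_j:=\log V_j$. On $I_j:=[t_j-(d+4)M,\,t_{j+1}-(d+4)M]$ define the \textbf{$j$-th pulse} by
\begin{equation}\label{eq:pulse}
\hat x(t):=V_{j-1}+U_j(t)+W_j(t)+\sum_\sigma\Lambda R^\sigma_{j-N}F_\sigma\bigl(t-\log(\Lambda R_{j-N}^\sigma)-(\sigma-1)M\bigr),
\end{equation}
where the sum is over the linear zones and the two other terms are as follows.
\begin{itemize}
\item $W_j(t)$ is $\delta\Lambda^2V_{j-2N}$ times the integral in \eqref{eq:Psitilde}, taken at $y=y_{j-N}$ and over $\delta s\le t-\log(\Lambda^2V_{j-2N})$. Its final value is $\Phi_j$.
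\item On the time interval that corresponds to the plateau, the sum of $V_{j-1}$ and the clock term has the form $ce^t-L_j$. This defines $L_j$, and we put
\[
U_j(t):=e^\tau L_{j-N}\int_{-\infty}^{c-L_{j-N}e^{\tau-t}}\frac{f(u)}{(c-u)^2}\,du .
\]
Its final value is $0$, by \eqref{eq:null}.
\end{itemize}
We call the resulting function $x$ a \textbf{pulse train}.

\begin{proposition}\label{prop:train}
Every pulse train is a solution of \eqref{eq:dde}.
\end{proposition}
\begin{proof}
Write $\xi:=t-t_j$. We say that something happens \emph{at position $\sigma$} if it happens within $|\xi-\sigma M|\le K$. All positions below are multiples of $1/(4d)$, so different positions give disjoint time intervals if $M$ is large. We take $\eps$ so small that $2\eps e^{(d+4)M}<x_-/4$. Then $I_j$ contains all these intervals. Note that $t_j=t_{j-N}+\tau+M+O(\delta)$.
\begin{steps}
\item Each term in \eqref{eq:pulse} varies at one position only. The term of the linear zone $\sigma$ varies at $\sigma-1$, and $W_j$ varies at $0$. The term $U_j$ varies at $-d-3$, as will be clear from step 3.

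The correction and the reference have final value zero. The clock takes $\hat x$ from $V_{j-1}$ to $C_j$. The two terms of register $i$ vary at $-i\mp\frac i{4d}$. Between these positions $\hat x=V_j(1+\kappa_i+O(\delta))$, and together they add
\[
-\kappa_i\Lambda D^{i-1}_{j-N}=D^i_j .
\]
Finally, $W_j$ adds $\Phi_j=D_j^0$. So $\hat x$ ends at $V_j$, and consecutive pulses fit together.

\item Before the clock term starts, $x$ stays below all zones. Indeed, $V_{j-1}e^{-t}<x_-/4$, the correction term is nonpositive, and
\[
e^{-t}|U_j(t)|\le\frac{\|f\|_{L^1}}{c-x_+}<\frac{x_-}4
\]
for large $c$.

\item The clock term takes $x$ from below $x_-/2$ to $C_je^{-t}\ge e^{(d+2)M-K}>2x_+$. The two transitions at the ends of the plateau last $O(c^{-2})$, so for large $c$ they change $x$ by an arbitrarily small amount. Hence $x$ rises through a neighborhood of $[x_-,x_+]$ strictly within the plateau interval, and it does so along $x=c-L_je^{-t}$. Substitution into \eqref{eq:hat} shows that one delay later this rise adds precisely $U_{j+N}$.

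\item After the clock term has ended we have $V_j/2\le\hat x\le KV_j$, so $-\log x=\xi+O(1)$. Thus $x$ descends through every zone, and it visits the zone $\sigma$ only at position $\sigma$. Compare the table with step 1. At the position of a linear zone no term varies, and $\hat x=R_j^\sigma$. In particular, the two zones of register $i$ are passed just before and just after the addition of $D_j^{i-1}$. By \eqref{eq:emission}, these passages add precisely the linear terms of pulse $j+N$.

At position $1$ only the reference term varies. With $t=\log(\Lambda V_{j-N})+M+\delta s$ we have there
\[
x(t)=e^{-M}e^{-\delta s}\bigl(1+\delta y_j+\delta m(s)\bigr).
\]
Substitution into \eqref{eq:hat} shows that this passage adds precisely $W_{j+N}$.
\end{steps}
We have now accounted for all visits of $x$ to the support of $f$, and for all terms of \eqref{eq:pulse}. So \eqref{eq:hat} holds.
\end{proof}

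\subsection{Nearby solutions}
Pulse trains form a finite-dimensional family. We show that it captures all nearby solutions in finite time.

\begin{proposition}\label{prop:collapse}
There is $t_*=t_*(\tau)$ with the following property. Let $x^*$ be a pulse train coming from a complete orbit in $\Omega$. If $\varphi\in X$ is close enough to $x_0^*$, then the solution $x$ with $x_0=\varphi$ coincides with a pulse train for $t\ge t_*-\tau$. For each fixed sufficiently late $j$, the state $\mathbf{s}_j$ of this train is a smooth function of $\varphi$.
\end{proposition}
\begin{proof}
By continuous dependence, $x$ is uniformly as close to $x^*$ as we wish on any given compact time interval. We use the intervals $I_j$ and the positions of $x^*$. The first $N$ pulses that lie entirely in $t>0$ form the first generation, the next $N$ the second, and so on.
\begin{steps}
\item Away from the positions listed in step 1 of the previous proof, $x^*(t-\tau)$ has positive distance from the support of $f$. So there $f(x(t-\tau))=0$, and $\hat x$ is locally constant. We \emph{define} $C_j$, $V_j$, $R_j^\sigma$ and $D_j^i$ for $x$ as the corresponding constant values and their differences, and we put $\Phi_j:=D_j^0$. These numbers are linear combinations of values of $x$ at fixed times, hence smooth functions of $\varphi$. Similarly, while $x$ rises through $[x_-,x_+]$, the value $x(t-\tau)$ lies in the plateau. So $\dot x=c-x$ during the rise.

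\item Thus, from the first generation on, the rise and the passages through the linear zones follow exact exponentials. From the second generation on, the terms that they produce therefore have exactly the form given in \eqref{eq:pulse}. This includes the reference term. From the third generation on, the same is then true of $W_j$.

We now have the equations for $C_j$ and $\Phi_j$ in \eqref{eq:rec}, as well as
\[
V_j=C_j+\sum_{i=0}^dD_j^i,\qquad D_j^i=-\kappa_i\Lambda D^{i-1}_{j-N}\quad(i\ge1).
\]
After $d$ further generations this gives $D_j^i=H_i\Lambda^i\Phi_{j-iN}$, so all of \eqref{eq:rec} holds.

\item The resulting state is close to that of $x^*$, so it corresponds to a point of $\cO$. The pulse train that it generates agrees with $x$ on an interval of length $\tau$, and hence at all later times. The number of generations used depends only on $d$. \qedhere
\end{steps}
\end{proof}

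\section{Proof of the main theorem and consequences}\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The choices in Section~\ref{sec:feedback} give suitable parameters in the sense of Section~\ref{sec:lattice} for all large $\tau$, and $f$ does not depend on $\tau$. We have $N=\lfloor(\tau+M)/P\rfloor$. Put $\lambda_*:=(\log2)/p$.
\begin{steps}
\item \emph{Embedding.} Points $\be$ near $\Omega$ have any prescribed finite number of preimages under $\cR$. So the state $\mathbf{s}_0=\mathbf{1}+\delta\be$ defines a pulse train $x^\be$ on $[-2\tau,\infty)$, which depends smoothly on $\be$. Multiplying all $V_j$ and $\Phi_j$ by $e^s$ delays a pulse train by $s$. Therefore
\[
x^\be(t+T(\be))=x^{\cR(\be)}(t),\qquad T(\be):=-\log\eps_N-\log\chi(w_1),
\]
with $w_1$ given by \eqref{eq:R}. Uniformly in $\be$, we have $T\to P$ and $NT/\tau\to1$ as $\tau\to\infty$.

Let $\cY$ be the suspension of $\cR$ near $\Omega$ with roof $T$. It is a manifold of dimension $(d+3)N$ with a smooth local flow $\Sigma_\cY$. Let $\hat\Omega\subseteq\cY$ be the suspension of $\Omega$. The map $\Theta(\be,t):=x_t^\be$ is smooth from $\cY$ to $X$ and intertwines $\Sigma_\cY$ and $\Sigma$. Near each point of $\cA_\tau:=\Theta(\hat\Omega)$, Proposition~\ref{prop:collapse} gives a smooth map $\pi$ into $\cY$ with
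\begin{equation}\label{eq:factor}
\Sigma(t_*,\cdot)=\Theta\circ\pi,\qquad\pi\circ\Theta=\Sigma_\cY(t_*,\cdot).
\end{equation}
So $\Theta$ is an immersion along $\hat\Omega$. It is injective on $\hat\Omega$, because a pulse train determines its numbers $V_j$ and $\Phi_j$ up to a shift of the index, and $\cR$ is injective. Hence $\Theta$ embeds a neighborhood of $\hat\Omega$, and \eqref{eq:factor} defines a single map $\pi$ on a neighborhood of $\cA_\tau$.

\item \emph{Hyperbolicity.} By Proposition~\ref{prop:lattice}, $\hat\Omega$ is a transitive hyperbolic attractor of $\Sigma_\cY$, of the form stated in (iv). By \eqref{eq:factor}, $\cA_\tau$ attracts a neighborhood in $X$ uniformly, and
\[
X=\operatorname{ran}D\Theta\oplus\ker D\pi
\]
over $\cA_\tau$. The derivative of $\Sigma(t_*,\cdot)$ vanishes on $\ker D\pi$. Take for $E^u$ the image under $D\Theta$ of the unstable bundle of $\hat\Omega$, and for $E^s$ the preimage under $D\pi$ of its stable bundle. This is the required splitting. For any invariant measure, the Lyapunov exponents in $X$ are those in $\cY$ together with $-\infty$.

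\item \emph{The physical measure.} Suspend the SRB measure of $\cR$ given by (S), and let $\mu_\tau$ be its image under $\Theta$. This is an ergodic SRB measure. The points of $\cY$ near $\hat\Omega$ that are not generic for it form a Lebesgue null set $\mathcal{N}$. If $\pi(\varphi)\notin\mathcal{N}$, then $\varphi$ is generic for $\mu_\tau$.

Fix a point of $\cA_\tau$ and let $\mathcal{T}$ be the finite-dimensional space $\operatorname{ran}D\Theta$ at that point. On a small ball around the point, $\pi$ restricts to a local diffeomorphism on every translate of $\mathcal{T}$. So the part of $\pi^{-1}(\mathcal{N})$ in this ball meets every such translate in a null set, and it is shy. Finitely many of these balls cover $\cA_\tau$. Hence $\mu_\tau$ is physical.

\item \emph{Exponents and entropy.} The nonzero exponents and the entropy of the flow are those of $\cR$ divided by the mean of $T$. Since $\log\Gamma_\pm=(1\pm\gamma/2)p\lambda_*$, Proposition~\ref{prop:lattice} gives (i) for large $\tau$. The entropy formula in (S) then gives the claim about $\mu_\tau$ in (ii). The topological entropy of $\cR$ on $\Omega$ is $N\log2/(pN)=\lambda_*$. So that of $\cA_\tau$ lies between $\lambda_*/\max T$ and $\lambda_*/\min T$, which completes (ii).

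\item \emph{Dimensions.} Every Borel set of positive $\mu_\tau$-measure meets some $(N+1)$-dimensional weak unstable manifold in a set of positive volume. So it has Hausdorff dimension at least $N+1$. On the other hand, $\cA_\tau$ is a compact subset of a submanifold of dimension $(d+3)N$. Finally, $N+1$ exponents are nonnegative and only $(d+3)N$ are finite, which bounds the Kaplan--Yorke dimension in the same way. This proves (iii). \qedhere
\end{steps}
\end{proof}

\begin{corollary}\label{cor:dense}
Every bounded continuous function $f_0:\RR\to\RR$ is a uniform limit of smooth functions for which the conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}
\begin{proof}
Let $x_0$ be a fixed point of $f_0$. Approximate $f_0$ uniformly by a smooth function $f_1$ that equals $x_0$ near $x_0$. With $f$ from Theorem~\ref{thm:main}, consider
\[
x\mapsto f_1(x)+s\,f\bigl((x-x_0)/s\bigr).
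\]
All solutions in $\cA_\tau$ are bounded by $\|f\|_\infty$. So for small $s>0$, independent of $\tau$, the substitution $x\mapsto x_0+sx$ conjugates the two equations near $\cA_\tau$.
\end{proof}

The theorem also carries over to abstract DDEs \eqref{eq:abstract}. Suppose that $B$ generates an exponentially stable semigroup on a real Banach space $Y$, and that $Bb=-b$, $B^\star b^\star=-b^\star$ and $\langle b,b^\star\rangle=1$. Take $F(\varphi):=f(\langle\varphi(-\tau),b^\star\rangle)\,b$. Along $Y=\RR b\oplus\ker b^\star$ the equation splits into \eqref{eq:dde} and an exponentially stable linear equation. It therefore has the same hyperbolic attractor and physical measure, with the same positive exponents and entropy.

\section{Conclusion and outlook}
Farmer's law is a true property of some smooth scalar delay equations. It holds for an open set of initial histories, up to a shy set, and for every sufficiently large delay. In particular, for a fixed nonlinearity no reduction of a dimension bounded in $\tau$ can describe all attractors, and the dimension that is needed may grow linearly.

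Three questions remain. First, our $f$ is far from unimodal, and the approximation in Corollary~\ref{cor:dense} is only uniform. The law for the Mackey--Glass nonlinearity remains open. Second, Lemma~\ref{lem:kernel} uses an exact cancellation. We have not shown that the conclusions hold on a $C^1$-neighborhood of $f$ that is independent of $\tau$, and we expect that the drift of the pulses prevents this within the uniformly hyperbolic class. Third, we have proved convergence of the topological entropy and of $N/\tau$. For the metric entropy and for the dimension per unit of delay we have two-sided bounds only, and it would be interesting to prove that they converge too.

\end{document}
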